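\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Aq}{A_{\mathfrak q}(\lambda)}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\triangleright}
\newcommand{\Ann}{\operatorname{Ann}}

\begin{document}
\title{The unitary dual of $U(p,q)$ with integral infinitesimal character}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the irreducible unitary representations of $U(p,q)$ with integral infinitesimal character, for all $p$ and $q$. Those with infinitesimal character in $\rho+\Z^{p+q}$ are the weakly fair $\Aq$-modules, as conjectured by Trapa and Vogan. The others occur only for $p=q$, and are induced from unitary characters. We also show that the integral part of any unitary representation with real infinitesimal character is a weakly fair $\Aq$-module.
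\end{abstract}
\maketitle

\section{Introduction}
The unitary dual of a real reductive group is known in closed form for only a few families, and $G=U(p,q)$ is not one of them. The algorithm of \cite{ALTV} decides whether one given module is unitary, but a list of all unitary modules requires an argument that is uniform in the rank.

In this manuscript, we give such a list for all $p$ and $q$ when the infinitesimal character $\Lambda$ is integral. Put $n=p+q$. A conjecture of Vogan, recorded by Trapa \cite[Conjecture 1.1]{T01}, says that the irreducible unitary modules for which $\Lambda$ is a weight translate of $\rho$ are the weakly fair $\Aq$-modules. Following \cite[Section 5]{WZ}, we take this to mean $\Lambda\in\rho+\Z^n$. The conjecture was known for regular $\Lambda$ by Salamanca-Riba \cite{SR}, and for spherical modules by Barbasch \cite{B04}. Wong and Zhang \cite{WZ} deduced it for $q\le2$ from their classification of the whole unitary dual of those groups.

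We have two objectives. The first is to prove the conjecture for all $p$ and $q$. We prove a stronger statement (Theorem \ref{thm-main}): \emph{if $X$ is irreducible and unitary with any real infinitesimal character, then the integral part of its Langlands data defines a weakly fair $\Aq$-module.}

The second concerns the other meaning of `integral', namely $\langle\Lambda,\alpha^\vee\rangle\in\Z$ for all roots $\alpha$. For $p=q$ this allows a second coset $\rho+(\frac12,\dots,\frac12)+\Z^n$. No $\Aq$-module has infinitesimal character in it, so with this reading the conjecture fails already for $U(1,1)$. We show that \emph{the irreducible unitary modules in the second coset are exactly those induced from unitary characters of Levi subgroups $\prod_jGL(m_j,\C)$} (Theorem \ref{thm-bad}). Dong and Wong \cite[Section 6]{DW} report counterexamples on $U(p,p)$ to the conjecture in its original wording. We have not re-examined their examples; by our two theorems, any counterexample lies in the second coset and has the form just described.

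Our starting point comes from Atobe and M\'inguez \cite{AM}. They proved that, for split $p$-adic $SO_{2n+1}$ and $Sp_{2n}$, the good parity part of a unitary representation is of Arthur type, and they asked about real groups. Their idea is to induce the given representation together with a unitary Speh representation fitted to its Langlands data. The purely bad parity case for those groups is studied in \cite{Lo}. A dictionary between their Jacquet functors and translation functors for $U(p,q)$ is given in \cite{DHXZ}. Our proof uses no $p\,$-adic results and no endoscopy. We remove segments by cohomological induction, and detect non-unitarity by a numerical invariant of annihilators. We do not determine the complementary series at non-integral $\Lambda$, which \cite{WZ} does for $q\le 2$.

Section \ref{sec-prelim} fixes notation and lists the known results that we use. Section \ref{sec-seg} introduces the invariant and explains how to remove a segment. Sections \ref{sec-good} and \ref{sec-bad} treat the two cosets, and Section \ref{sec-app} gives applications to Arthur packets and Dirac series.

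\section{Preliminaries}\label{sec-prelim}
\subsection{Langlands data}
Modules have finite length and real generalized infinitesimal character. We twist all modules of $U(p,q)$ by $\det^{(n-1)/2}$, on a double cover if necessary, and call the coordinates of the resulting infinitesimal character the {\bf letters}. Thus $\Lambda\in\rho+\Z^n$ means that all letters are integers. Induction is normalized so that it preserves letters. We write $\sigma\times\sigma'$ and $\sigma\rtimes M$ for real parabolic induction from $GL(k,\C)\times GL(l,\C)$ and $GL(k,\C)\times U(p,q)$, and $\one$ for the trivial module of $U(0,0)$. The Hermitian dual of $M$ is $M^h$. Every irreducible module of $U(p,q)$ is Hermitian.

A {\bf segment} is a set $[B,A]=\{B,B+1,\dots,A\}\subset\frac12\Z$; it is empty if $B=A+1$. We write $M\preceq x$ if no letter of $M$ in $x+\Z$ exceeds $x$.

For real $a,b$ with $a+b\in\Z$, let $(a,b)$ be the character $z^a\bar z^{-b}$ of $GL(1,\C)$. Its letters are $a,b$, and $(a,b)^h=(b,a)$. For $L=\{a,\dots,a-m+1\}$ and $R=\{b,\dots,b+m-1\}$, let $\langle L,R\rangle$ be the one-dimensional quotient of
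\begin{equation}\label{eq-char}
(a,b)\times(a-1,b+1)\times\dots\times(a-m+1,b+m-1).
\end{equation}
For a segment $J$, the character $S_J:=\langle J,J\rangle$ is unitary.

The {\bf data} of an irreducible module $X$ consist of a multiset of {\bf pairs} $(a_j,b_j)$, with $a_j>b_j$ or $a_j=b_j\notin\Z$, and an irreducible tempered module $\pi$ with integer letters. Order the pairs so that the exponents $a_j-b_j$ decrease. Then $X$ is the unique irreducible quotient of the standard module
\[(a_1,b_1)\times\dots\times(a_k,b_k)\rtimes\pi .\]
It occurs once there, and the other composition factors have strictly smaller exponents in the dominance order \cite[Chapter IV]{BW}. Consequently, a map from a standard module to the Hermitian dual of a standard module is zero or has irreducible image. The {\bf integral part} $X_{\rm int}$ is the irreducible module obtained by deleting the pairs with non-integer letters.

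\begin{lemma}\label{lem-quot}
Let $\tau=(A,b_1)\times\dots\times(A,b_k)$ with $A\in\frac12\Z$ and $b_j<A$. Let $M$ be irreducible, with no pair $(a,b)$ such that $a\in A+\Z$ and $a>A>b$. Then $\tau$ is irreducible and $\tau\rtimes M$ is a quotient of a standard module. Its unique irreducible quotient $\tau\tr M$ has the data of $M$ together with the pairs $(A,b_j)$.
\end{lemma}
\begin{proof}
The product $(a,b)\times(a',b')$ is reducible only if $a-a'$ and $b-b'$ are integers of opposite signs. So $(A,b_j)$ commutes with the other factors of $\tau$, and with every pair of $M$ of larger exponent.
\end{proof}

\subsection{Translation functors and cohomological induction}
For $i\in\frac12\Z$, let $E_i$ be the functor which tensors with $\C^n$ and projects so that one letter $i$ becomes $i+1$. Its biadjoint $F_i$ changes one letter $i+1$ into $i$. Let $\mathcal K$ be the sum of the complexified Grothendieck groups of all $U(p,q)$. For a segment $I$, the $E_i,F_i$ with $i,i+1\in I$ generate a locally finite polynomial action of $\gl_I\cong\gl(|I|,\C)$ on $\mathcal K$. Its weights are the multiplicities of the letters. The same holds for $GL(k,\C)$ and for category $\mathcal O$ (cf.\ \cite[Section 4]{BK}).

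Let $u\circ v$ be the Euler characteristic of cohomological induction from $U(c,d)\times U(p,q)$. We choose the parabolic subalgebra and the sign so that $u\circ v$ is the usual good range module when the letters of $u$ exceed those of $v$. This product on $\mathcal K$ is associative. The $E_i$ and $F_i$ obey the Leibniz rule for both $\circ$ and $\rtimes$, and
\begin{equation}\label{eq-comm}
\sigma\rtimes(u\circ v)=(\sigma\rtimes u)\circ v=u\circ(\sigma\rtimes v).
\end{equation}
In the good range, \eqref{eq-comm} is the agreement of the two constructions of standard modules \cite[Chapter XI]{KV}. The general case follows by coherent continuation.

For a segment $J\subset\Z$ and $c+d=|J|$, let $J^{c,d}$ be the unitary character of $U(c,d)$ with letters $J$. We write $\{x\}^\pm$ for $\{x\}^{1,0}$ and $\{x\}^{0,1}$. The tempered modules $\pi$ above are the nonzero products $\{x_1\}^\pm\circ\dots\circ\{x_k\}^\pm$ with $x_1\ge\dots\ge x_k$.

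\begin{theorem}[\cite{T01}, Theorem 3.1, Lemma 3.5, Theorem 9.1]\label{thm-trapa}
Weakly fair $\Aq$-modules are zero or irreducible unitary. If the largest letters of the characters $\chi_j=J_j^{c_j,d_j}$ weakly decrease, then $\chi_1\circ\dots\circ\chi_r$ is an $\Aq$-module in the mediocre range, and is zero or isomorphic to a weakly fair one.
\end{theorem}

\begin{lemma}\label{lem-std}
Let $U,M,X$ be irreducible, and $A,i\in\Z$.
\begin{itemize}
\item[(a)] If every letter of $U$ exceeds every letter of $M$, then $U\circ M$ is irreducible. Its pairs are those of $U$ and $M$, and its tempered part is the product of theirs.
\item[(b)] Suppose no letter of $\sigma$ is congruent modulo $\Z$ to a letter of $M$. Then the composition factors of $\sigma\rtimes M$ are obtained, with multiplicities, by adjoining the data of $M$ to those of the composition factors of $\sigma\rtimes\one$.
\item[(c)] Let $M\preceq A-1$. No composition factor of $\{A\}^\pm\circ M$ has a pair $(A,\cdot)$, and none of $(A,b)\rtimes M$ has a pair $(A,b')$ with $b'<b$.
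\item[(d)] If $X\preceq A$ and $A$ is a letter of its tempered part, then $X=\{A\}^\pm\circ X_1$ for an irreducible $X_1$ with the same pairs.
\item[(e)] Suppose $i$ and $i+1$ each occur once in $X$, and $F_iX=0$. If $X$ has a pair $(i,b)$, then it has a pair $(i+1,b')$ with $b'<b$.
\end{itemize}
\end{lemma}
\begin{proof}
Parts (a) and (d) describe Langlands data in the good and weakly good range \cite[Chapters VIII and XI]{KV}. Part (e) is the description of the $\tau$-invariant for complex roots \cite[Chapter 8]{V81}.

For (b) and (c), translate the letters of $\sigma$, respectively the letter $A$, far upwards. No integral wall is crossed. Then (b) and the first half of (c) follow from (a) and \eqref{eq-comm}. The second half follows because $A-b$ is now the largest exponent.
\end{proof}

\subsection{Degenerate principal series}
We use the following results. Parts (a) and (c) are in \cite{L94}, which determines the composition factors and their unitarity. For (b) see \cite{M96}, and for (d) see \cite{HL}.
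\begin{lemma}\label{lem-dps}
Let $J\subset\Z$ be a nonempty segment.
\begin{itemize}
\item[(a)] $\langle L,R\rangle\rtimes\one$ is irreducible if its letters are not integers.
\item[(b)] $S_J\rtimes\one=\sum_{c+d=|J|}J^{c,d}\circ J^{d,c}$ in $\mathcal K$.
\item[(c)] $\langle J+1,J-1\rangle\rtimes\one$ has a non-unitary composition factor.
\item[(d)] $\langle L,R\rangle\times\langle L',R'\rangle$ is irreducible if one of $L,L'$ contains the other.
\end{itemize}
\end{lemma}

\section{Segments in irreducible modules}\label{sec-seg}
\subsection{The invariants $g_I$}
\begin{definition}
For a nonempty segment $I$ and a weight vector $v$, let $g_I(v)$ be the least multiplicity of a given letter of $I$ in a weight of $U(\gl_I)v$.
\end{definition}
By Weyl group symmetry, the choice of letter does not matter. For a module $M$, the number $g_I(M)$ is the least multiplicity of that letter in a nonzero $TM$, where $T$ runs over monomials in the generators of $\gl_I$. It is therefore the minimum of $g_I$ over the composition factors of $M$. Whether $TM$ vanishes depends only on $\Ann M$, and
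\begin{equation}\label{eq-mono}
\Ann M\subset\Ann M'\ \Longrightarrow\ g_I(M)\le g_I(M').
\end{equation}
The Leibniz rule gives
\begin{equation}\label{eq-add}
g_I(u\circ v)\ge g_I(u)+g_I(v),\qquad g_I(\sigma\rtimes M)=g_I(\sigma)+g_I(M),
\end{equation}
with equality in the second formula because nothing cancels there. Also, $g_I(J^{c,d})$ is $1$ if $I\subset J$ and $0$ otherwise, and $g_I(S_J)$ is twice this.

For a word $w$, let $L(w)$ be the simple highest weight module of highest weight $w-\rho$. For $I=[B,A]$, let $\gamma_I(w)$ be the largest number of disjoint subsequences of $w$ equal to $A,A-1,\dots,B$.

\begin{lemma}\label{lem-word}
$g_I(L(w))=\gamma_I(w)$.
\end{lemma}
\begin{proof}
The socle of $E_iL(w)$ is zero or $L(\tilde e_iw)$, where $\tilde e_i$ is the crystal operator on words \cite[Section 4]{BK}. For $i,i+1\in I$, these two simple modules have the same $g_I$, since each is a composition factor of a translate of the other.

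By Greene's theorem \cite{G}, $\gamma_I(w)$ is the number of columns of length $|I|$ in the Robinson--Schensted tableau of $w$ restricted to $I$. Crystal operators preserve its shape. So we may assume that $L(w)$ gives a highest weight vector for $\gl_I$. Then both numbers equal the multiplicity of $B$ in $w$.
\end{proof}

By Duflo's theorem \cite{D}, an irreducible $X$ has $\Ann X=\Ann L(w)$ for some $w$. We call $w$ a {\bf word for $X$}; then $g_I(X)=\gamma_I(w)$.

\begin{lemma}\label{lem-sub}
Let $w$ be a word for $X$, and let $W$ be an irreducible submodule of $\langle L_1,R_1\rangle\times\dots\times\langle L_k,R_k\rangle\rtimes X$. Then
\[g_I(W)\le\gamma_I(R_1\cdots R_k\,w\,L_k\cdots L_1),\]
where each $L_j$ and $R_j$ is written in decreasing order.
\end{lemma}
\begin{proof}
Let $\mathfrak l+\mathfrak n$ be the complexified parabolic subalgebra, and let $u$ be the word on the right. By Frobenius reciprocity, $W/\mathfrak nW$ maps onto the (shifted) inducing module $\xi$. Let $\varphi:U(\mathfrak g)\to U(\mathfrak l)$ be the projection along $\mathfrak nU(\mathfrak g)+U(\mathfrak g)\bar{\mathfrak n}$. Considering elements of weight zero for the centre of $\mathfrak l$, we get $\varphi(\Ann W)\subset\Ann\xi$.

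Replace $X$ by $L(w)$ in $\xi$ to obtain $\xi'$, with the same annihilator. The simple quotient of $U(\mathfrak g)\otimes_{\mathfrak l+\bar{\mathfrak n}}\xi'$ is $L(u)$; the order of the blocks is reversed because $\bar{\mathfrak n}$ kills $\xi'$. The submodule $(\Ann W)L(u)=(\Ann W)\xi'$ has zero component in $\xi'$, so it is zero. Now use \eqref{eq-mono} and Lemma \ref{lem-word}.
\end{proof}

\subsection{Lowering a segment}
For $J=[B,x]$ put
\[\Phi_J=F_xF_{x-1}\cdots F_B,\qquad T_{J,t}=\Phi_J\Phi_{J+1}\cdots\Phi_{J+t-1}.\]
These functors lower the letters $J+1$, respectively $J+t$, to $J$.

\begin{lemma}\label{lem-pass}
Suppose $g_{J+1}(u)\ge1$, and the letter $x+1$ occurs once in $u$ and not in $v$. Then in the Leibniz expansion of $\Phi_J(u\otimes v)$, every term other than $\Phi_Ju\otimes v$ vanishes.
\end{lemma}
\begin{proof}
The operator $F_x$ must act on $u$. Suppose $F_{j-1}$ is the last operator to act on $v$. Then $u$ receives $F_x\cdots F_j$, together with some $F_i$, $i\le j-2$, which commute with it. But $F_x\cdots F_j\in U(\gl_{J+1})$ removes the only letter $x+1$, so it kills $u$.
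\end{proof}

Let $t\ge|J|$. Call an irreducible module $X^+$ {\bf $(J,t)$-split} if its letters among $x+1,\dots,x+t$ are exactly $J+t$, each once, and $F_iX^+=0$ whenever $i,i+1\in J+t$. The next proof follows the usual localization method \cite{BB}.

\begin{proposition}\label{prop-irr}
If $X^+$ is $(J,t)$-split, then $T_{J,t}X^+$ is zero or irreducible. If it is nonzero, it determines $X^+$.
\end{proposition}
\begin{proof}
Order the letters so that each class modulo $\Z$ is contiguous and weakly decreasing. Let $\mathcal P$ be the partial flag variety with a block of size $m=|J|$ at the position of $J+t$, and all other blocks of size one. For $0\le s\le t$, let $\mathcal D_s$ be the sheaf of twisted differential operators on $\mathcal P$ whose parameter has $J+s$ in the big block.

The parameter of $\mathcal D_t$ is dominant, so all quasi-coherent $\mathcal D_t$-modules are acyclic. The conditions $F_iX^+=0$ say that the irreducible localization of $X^+$ is pulled back from $\mathcal P$. So $X^+$ is the space of sections of an irreducible $\mathcal D_t$-module.

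For any quasi-coherent $\mathcal D_t$-module $\mathcal M_t$, let $\mathcal M_s$ be the $\mathcal D_s$-module obtained by twisting with a line bundle. The sheaf $\mathcal M_s\otimes(\C^{n*})^{\otimes m}$ is filtered by tensor products of $\mathcal M_s$ with irreducible homogeneous bundles. For $s\ge1$, the letter $x+s$ occurs only in the big block. Lowering it there takes all $m$ tensor factors, through their top exterior power. Hence the direct summand $\Phi_{J+s-1}\mathcal M_s$ of this sheaf is $\mathcal M_{s-1}$. By descending induction every $\mathcal M_s$ is acyclic, and $\Gamma(\mathcal M_0)=T_{J,t}\Gamma(\mathcal M_t)$.

Thus $\Gamma=\operatorname{Hom}(\mathcal D_0,\cdot)$ is exact, and it identifies $\Gamma(\mathcal D_0)$-modules with a Serre quotient of $\mathcal D_0$-modules. Finally, $U(\mathfrak g)\to\Gamma(\mathcal D_0)$ is onto, because the moment map of $T^*\mathcal P$ is birational onto a normal variety \cite{BoB,KP}. Both claims follow.
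\end{proof}

For large $t$, Lemma \ref{lem-pass} gives $J^{c,d}\circ M=T_{J,t}((J+t)^{c,d}\circ M)$ whenever $M\preceq x$. So we obtain:
\begin{corollary}\label{cor-irr}
Let $J=[B,x]\subset\Z$, and let $M\preceq x$ be irreducible. Then $J^{c,d}\circ M$ is zero or irreducible. For fixed $J$, a nonzero product determines $c$, $d$ and $M$.
\end{corollary}

\begin{lemma}\label{lem-ext}
Let $I=[B,A]\subset\Z$ with $B<A$, and $J=[B+1,A-1]$. If $M\preceq A-1$ is irreducible and $J^{c,d}\circ M\ne0$, then
\[(A,B)\tr(J^{c,d}\circ M)=I^{c+1,d+1}\circ M.\]
\end{lemma}
\begin{proof}
Zuckerman's formula writes a one-dimensional module as the alternating sum of all standard modules with its letters. Comparing it for $I$ and $J$ shows that $(A,B)\rtimes J^{c,d}-I^{c+1,d+1}$ is a combination of standard modules without the pair $(A,B)$. Each of these has the form $(A,b)\rtimes U$ with $b>B$, or $\{A\}^\pm\circ U$, where $U\preceq A-1$.

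Multiply on the right by $M$. By \eqref{eq-comm} and Lemma \ref{lem-std}(c), these terms contribute no irreducible module with the pair $(A,B)$. So $(A,B)\tr(J^{c,d}\circ M)$ occurs in $I^{c+1,d+1}\circ M$, and Corollary \ref{cor-irr} applies.
\end{proof}

\subsection{Removing a segment}
\begin{proposition}\label{prop-peel}
Let $X$ be irreducible with largest integer letter $x$, and let $J=[B,x]$ satisfy $g_J(X)\ge1$. Then either $X=J^{c,d}\circ X'$ for some irreducible $X'\preceq x$, or $X$ has a pair $(x,b)$ with $b<B$.
\end{proposition}
\begin{proof}
Put $m=|J|$. Take $t\ge m^2$ so large that $J+t$ lies above all letters of $X$, and let $H\subset\Z$ be a segment containing $J+t$ and the integer letters of $X$.

The polynomial module $U(\gl_H)X\subset\mathcal K$ is a direct summand of a sum of tensor powers of $\C^H$. Since $g_J(X)\ge1$, the vector $X$ lies in the $\gl_J$-isotypic components whose highest weights have $m$ nonzero parts. So it is a sum of tensors $v_J\otimes v'$ with permuted factors, where $v_J$ is the wedge of the basis vectors indexed by $J$, and $v'\preceq x$.

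Replace $v_J$ by $v_{J+t}$ and project back to $\mathcal K$. We get a vector $v^+$ with $T_{J,t}v^+=X$, killed by the $F_i$ with $i,i+1\in J+t$. On this weight space the kernel of each such $F_i$ is spanned by irreducible modules, as $F_i$ is a translation to a wall. By Proposition \ref{prop-irr}, $X=T_{J,t}X^+$ for a $(J,t)$-split $X^+$.

Suppose no pair of $X^+$ has exactly one letter in $J+t$. Then $X^+=U\circ X'$ by Lemma \ref{lem-std}(a). The module $U$ has letters $J+t$ and is killed by the above $F_i$, so it is a character. Hence $X=J^{c,d}\circ X'$.

Otherwise Lemma \ref{lem-std}(e) gives $X^+=(x+t,b)\tr Z^+$ with $b\le x$. The module $Z^+$ is killed by the $F_i$ with $i,i+1\in[B+t,x+t-1]$. Indeed, if $F_iZ^+\ne0$, then $X^+$ is a quotient of $E_i((x+t,b)\rtimes F_iZ^+)$, and so $F_iX^+\ne0$.

For $y\ge\max(x,b+m)$, let $X_y$ be obtained from $X^+$ by lowering $J+t$ to $[y-m+1,y]$. Let $Z_y$ be obtained from $Z^+$ by lowering its top $m-1$ letters to $[y-m+1,y-1]$. No step touches the letter $b$, so
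\[X_y\ \text{ is a quotient of }\ (y,b)\rtimes Z_y .\]
If $b<B$, take $y=x$. Then $X$ has the pair $(x,b)$ by Lemma \ref{lem-quot}.

It remains to exclude $b\ge B$. We show by induction on $m$ that $T_{J,t}X^+=0$ for any split module with such a pair. Take $y=b+m>x$.

If a pair of $Z^+$ has exactly one of the top $m-1$ letters, then $Z^+$ has a pair $(x+t-1,b')$ with $b<b'\le x$, by Lemma \ref{lem-std}(e). The induction hypothesis for the segment $[b+1,y-1]$ gives $Z_y=0$.

If not, then $Z_y=[b+1,y-1]^{c,d}\circ M$ with $M\preceq x$, as above. By Proposition \ref{prop-irr} and Lemma \ref{lem-ext}, $X_y$ is zero or $[b,y]^{c+1,d+1}\circ M$. The latter has $g_{[b,y]}\ge1$. So it is killed by the next step $\Phi_{[b,y-1]}$ of $T_{J,t}$, which removes its only letter $y$.
\end{proof}

Removing the \emph{longest} segment keeps control of all the invariants.

\begin{lemma}\label{lem-long}
Let $J=[C,x]\subset\Z$, and let $X=J^{c,d}\circ X'\ne0$ with $X'\preceq x$ irreducible. Assume $g_{[C-1,x]}(X)=0$. For $I=[B,A]\subset\Z$ with $A\le x$, we have $g_I(X)\le g_I(X')+1$ if $B\in J$, and $g_I(X)\le g_I(X')$ if $B\notin J$.
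\end{lemma}
\begin{proof}
Let $\mathcal N$ be the kernel of $v\mapsto J^{c,d}\circ v$ on the span of the modules $\preceq x$. It is spanned by irreducible modules, by Corollary \ref{cor-irr}. The operators $E_i$ $(i<x)$ and $F_i$ $(i<x,\ i\ne C-1)$ kill $J^{c,d}$. So they commute with this map and preserve $\mathcal N$.

The algebra generated by $E_B,\dots,E_{A-1}$ is spanned by the products of a monomial in $E_{B+1},\dots,E_{A-1}$ with a monomial
\[T=E_B^{k_B}E_{B+1}^{k_{B+1}}\cdots E_{A-1}^{k_{A-1}} .\]
Among the generators of $\gl_I$, only $E_B$ reduces the multiplicity of $B$. So for some such $T$, the module $TX'$ is nonzero and contains $B$ exactly $g_I(X')$ times. Since $TX=J^{c,d}\circ TX'$, it suffices to show $TX'\notin\mathcal N$.

Suppose $TX'\in\mathcal N$. By adjunction, $X'$ is a composition factor of $F_{A-1}^{k_{A-1}}\cdots F_B^{k_B}TX'$. The $F_i$ with $i<C-1$ act first, and give a module $U\in\mathcal N$. So $X'$ is a composition factor of $T'U$, for a monomial $T'\in U(\gl_{[C-1,x]})$.

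By hypothesis, there is a monomial $T_0$ in $E_{C-1},\dots,E_{x-1}$ such that $T_0X$ is nonzero and has no letter $C-1$. Then $T_0X'\notin\mathcal N$, and hence $T_0T'U\notin\mathcal N$.

On the other hand, write $\gl_{[C-1,x]}=\mathfrak u^-\oplus\mathfrak b$. Here $\mathfrak b$ is the parabolic subalgebra stabilizing the line of $J^{c,d}$, and $\mathfrak u^-$ is spanned by the root vectors that create a letter $C-1$. The vector $T_0T'U$ has no such letter. By the Poincar\'e--Birkhoff--Witt theorem it lies in $U(\mathfrak b)U\subset\mathcal N$, a contradiction.
\end{proof}

\section{Unitary dual for $\Lambda\in\rho+\Z^n$}\label{sec-good}
\begin{theorem}\label{thm-main}
Let $X$ be an irreducible unitary module of $U(p,q)$ with real infinitesimal character. Then $X_{\rm int}$ is a weakly fair $\Aq$-module. In particular, an irreducible module with $\Lambda\in\rho+\Z^n$ is unitary if and only if it is a weakly fair $\Aq$-module.
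\end{theorem}
The `if' part is in Theorem \ref{thm-trapa}. The first assertion is proved in the next three subsections.

\subsection{Reduction}
Put $X_0=X$. If $X_j$ has an integer letter, let $x$ be the largest one, and let $J$ be the longest segment with largest element $x$ and $g_J(X_j)\ge1$. If the first alternative of Proposition \ref{prop-peel} holds, write $X_j=\chi_{j+1}\circ X_{j+1}$ with $\chi_{j+1}=J^{c,d}$, and continue. The process stops with
\[X=\chi_1\circ\dots\circ\chi_r\circ X_r ,\]
where the largest letters of the $\chi_j$ weakly decrease.

Suppose $X_r$ has no integer letter. Then it is a composition factor of some $\sigma\rtimes\one$, where $\sigma$ has no integer letter. By \eqref{eq-comm} and Corollary \ref{cor-irr}, $X$ is a composition factor of $\sigma\rtimes Y$, with $Y=\chi_1\circ\dots\circ\chi_r$. Lemma \ref{lem-std}(b) gives $X_{\rm int}=Y$, and Theorem \ref{thm-trapa} finishes the proof.

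Otherwise, let $A$ be the largest integer letter of $X_r$. By Proposition \ref{prop-peel}, $X_r$ has a pair $(A,B)$ such that $I=[B,A]$ satisfies $g_I(X_r)=0$. We will derive a contradiction. Let $N$ be the number of $\chi_j$ whose letters include $B$, or equivalently all of $I$. Lemma \ref{lem-long} gives
\begin{equation}\label{eq-upper}
g_I(X)\le N .
\end{equation}

By Lemma \ref{lem-std}(d), we may remove all letters $A$ from the tempered part of $X_r$. This appends characters $\{A\}^\pm$ to the list of $\chi_j$, and does not change $N$. After enlarging $r$, we have
\[X=\chi_1\circ\dots\circ\chi_r\circ X',\qquad X'=\tau\tr Z,\qquad Z\preceq A-1 .\]
Here $\tau=\tau'\times(A,B)$ is the product of all pairs $(A,b)$ of $X'$. Put $J=[B+1,A-1]$ and $S=S_J$. These may be empty.

\subsection{Passing to the good range}
Choose $t_1\gg\dots\gg t_r\gg0$. For irreducible $M\preceq A$ with letters among those of $S\rtimes X'$, put
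\[M^+=(\chi_1+t_1)\circ\dots\circ(\chi_r+t_r)\circ M .\]
This module is irreducible. Let $T$ be the composite of the functors that lower $\chi_r+t_r$ to $\chi_r$, then $\chi_{r-1}+t_{r-1}$ to $\chi_{r-1}$, and so on. By Lemma \ref{lem-pass},
\[TM^+=\chi_1\circ\dots\circ\chi_r\circ M,\qquad\text{and in particular}\qquad TX'^+=X .\]

Let $P$ be a module whose composition factors have the form $M^+$, and let $\sigma\preceq A$ be a module of $GL(k,\C)$. By the tensor identity, $F_i(\sigma\rtimes P)$ has a functorial three-step filtration. The middle quotient is $\sigma\rtimes F_iP$, and the outer ones lower a letter of $\sigma$. By Lemma \ref{lem-pass}, all outer terms vanish in the course of applying $T$. Therefore
\begin{equation}\label{eq-nat}
T(\sigma\rtimes P)\cong\sigma\rtimes TP .
\end{equation}
This isomorphism comes from replacing $\C^{n*}$ by its subquotient $V_0^\perp/V_0$, where $V_0$ is the isotropic subspace fixed by the parabolic subgroup. So it is natural in $\sigma$ and $P$, and compatible with induction in stages.

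An invariant Hermitian form $h$ on $P$ gives one on $TP$: tensor with the invariant form on $\C^{n*}$ and restrict to the summand. Call it $Th$. Distinct real infinitesimal characters are orthogonal, so $\operatorname{rad}Th=T(\operatorname{rad}h)$. For unitary $\sigma$, the description of \eqref{eq-nat} shows that it carries $T$ of the form induced from $h$ to the form induced from $Th$.

\subsection{A submodule of $S\rtimes X$}
By \eqref{eq-comm} and Lemma \ref{lem-dps}(b), the composition factors of $S\rtimes Z^+$ are the modules $M_c^+$, where $M_c$ runs over the nonzero products
\[M_c=J^{c,d}\circ J^{d,c}\circ Z,\qquad c+d=|J| .\]
They are irreducible and distinct by Corollary \ref{cor-irr}. A module isomorphic to its Hermitian dual, whose composition factors are Hermitian and distinct, is semisimple. Hence $S\rtimes Z^+=\bigoplus_cM_c^+$.

Let $R:\tau\times S\to S\times\tau$ be a nonzero map, for instance the leading Laurent coefficient of the standard intertwining operator. Let $\varpi:\tau\rtimes Z^+\to X'^+$ be the quotient map. Consider the composite
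\[f:\ \bigoplus_c\tau\rtimes M_c^+=\tau\times S\rtimes Z^+\xrightarrow{\ R\ }S\times\tau\rtimes Z^+\xrightarrow{\ \varpi\ }S\rtimes X'^+ .\]

We claim that $Tf\ne0$. The argument is modelled on \cite{KKKO}. Put $Z_1=TZ^+$, and let $U\subset S\times\tau$ be the image of $R$. By \eqref{eq-nat}, the image of $Tf$ is the image of $U\rtimes Z_1$ under
\[S\rtimes T\varpi:\ S\rtimes(\tau\rtimes Z_1)\longrightarrow S\rtimes X .\]
Work with smooth vectors, and let $H$ be the unitary group acting on $X$. Evaluation at the identity maps $U$ onto a dense subspace of the irreducible module $S\boxtimes\tau$. The flag manifold of $H$ carrying $\tau\rtimes Z_1$ is a closed submanifold of the one carrying $U\rtimes Z_1$, so smooth sections extend from it. Hence restriction of functions to $H$ maps $U\rtimes Z_1$ onto a dense subspace of $S\boxtimes(\tau\rtimes Z_1)$. The surjection $T\varpi$ does not kill this subspace, which proves the claim.

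Now take a nondegenerate invariant Hermitian form $h$ on $X'^+$. Induce it to $S\rtimes X'^+$ and pull it back by $f$. Let $Q$ be the quotient of the source of $f$ by the radical of the resulting form. Then $Q$ is the image of a map
\[\bigoplus_c\tau\rtimes M_c^+\longrightarrow\bigoplus_c(\tau\rtimes M_c^+)^h .\]
By Lemma \ref{lem-quot}, each summand of the source is a quotient of a standard module. So $Q$ is a direct sum of modules $\tau\tr M_c^+=(\tau\tr M_c)^+$.

Here we use that $X$ is unitary. The form $Th$ on $X$ is nondegenerate, hence definite, and so is the induced form on $S\rtimes X$. The radical of its pullback by $Tf$ is therefore $\ker Tf$. Thus $TQ\cong\operatorname{im}Tf\ne0$. It follows that, for some $c$, there is a nonzero irreducible submodule
\[W=\chi_1\circ\dots\circ\chi_r\circ(\tau\tr M_c)\ \subset\ S\rtimes X .\]

By Lemma \ref{lem-ext}, $\tau\tr M_c$ is a quotient of $\tau'\rtimes(I^{c+1,d+1}\circ J^{d,c}\circ Z)$. So \eqref{eq-add} gives
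\[g_I(W)\ge N+1 .\]
On the other hand, let $w$ be a word for $X$. Neither $A$ nor $B$ lies in $J$, so any subsequence $A,\dots,B$ of the word $JwJ$ lies inside $w$. Lemma \ref{lem-sub} and \eqref{eq-upper} give
\[g_I(W)\le\gamma_I(JwJ)=\gamma_I(w)=g_I(X)\le N .\]
This contradiction proves Theorem \ref{thm-main}.\qed

\begin{example}
Let $X=(1,-1)\tr\one$ be the two-dimensional module of $U(1,1)$. Here $r=0$ and $I=[-1,1]$. If $X$ were unitary, $S_{\{0\}}\rtimes X$ would contain $I^{2,1}\circ\{0\}^-$ or $I^{1,2}\circ\{0\}^+$ as a submodule. This is impossible, because $0,1,-1,0$ has no subsequence $1,0,-1$.
\end{example}

\section{Unitary dual for the second coset}\label{sec-bad}
If $\Lambda$ is integral on the coroots, then all letters are congruent modulo $\Z$. By the form of the Langlands data, either they are integers, or they lie in $\frac12+\Z$ and $p=q$. We now treat the second case.

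\begin{theorem}\label{thm-bad}
The irreducible unitary modules of $U(p,p)$ with all letters in $\frac12+\Z$ are exactly
\[S_{J_1}\times\dots\times S_{J_r}\rtimes\one,\qquad J_i\subset\tfrac12+\Z,\quad\textstyle\sum_i|J_i|=p .\]
\end{theorem}

In this section the data consist of pairs only. The pairs of $\langle L,R\rangle$ are the factors of \eqref{eq-char}, written with the larger letter first. Adjoining them to the data of $M$ gives a composition factor of $\langle L,R\rangle\rtimes M$. This is because all other standard modules in the expansion of that product have exponents of smaller norm. For fixed $A$ and $b<A$, put
\[\tau_b=\langle[b+1,A],[b,A-1]\rangle,\qquad S_b=S_{[b+1,A-1]} .\]
The pairs of $\tau_b$ are those of $S_b$ and one copy of $(A,b)$. The pairs of $S_{[b,A]}$ are those of $S_b$ and two copies of $(A,b)$.

\begin{lemma}\label{lem-bad}
Let $M$ be irreducible, and let all letters below lie in $\frac12+\Z$.
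\begin{itemize}
\item[(a)] If $M\preceq\min(\max L,\max R)$, then $\langle L,R\rangle\rtimes M$ is irreducible.
\item[(b)] If $M\preceq A-1$ and $A>b_1>\dots>b_k$, then $\tau_{b_1}\times\dots\times\tau_{b_k}\rtimes M$ is irreducible.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Exchanging $L$ and $R$ does not change the class in $\mathcal K$, so assume $\max L\ge\max R$. For $t\gg t'\gg0$, the module $\langle L+t,R+t'\rangle\rtimes M$ is irreducible, by \eqref{eq-comm} and Lemmas \ref{lem-dps}(a) and \ref{lem-std}(a). Apply $T_{R,t'}$ and then $T_{L,t}$. Lemma \ref{lem-pass} shows that the result is $\langle L,R\rangle\rtimes M$, and Proposition \ref{prop-irr} shows that it is irreducible.

(b) Use induction on $k$. Put $b=b_1$ and $Y'=\tau_{b_2}\times\dots\times\tau_{b_k}\rtimes M$. By Lemma \ref{lem-dps}(d), each of $S_b$, $\tau_b$ and $\tau_b^h$ commutes with every $\tau_{b_j}$, $j>1$. So $S_b\rtimes Y'$ is irreducible, by (a) and the induction hypothesis applied to $S_b\rtimes M$.

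As $\tau_b$ is a quotient of $(A,b)\times S_b$, Lemma \ref{lem-quot} shows that $\tau_b\rtimes Y'$ has a unique irreducible quotient, which occurs once. By (a), $\tau_b\rtimes M\cong\tau_b^h\rtimes M$. Hence $\tau_b\rtimes Y'$ is isomorphic to its Hermitian dual, and so it is irreducible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-bad}]
The listed modules are unitary. They are irreducible by Lemma \ref{lem-bad}(a), once the $J_i$ are ordered by their largest elements.

For the converse we use induction on $p$. We also use unitary reduction: if $S_J\rtimes X_1$ is irreducible and unitary, then $X_1$ is unitary. Let $X$ be unitary with largest letter $A$. It suffices to find $B\le A$ such that the data of $X$ contain the pairs of $S_{[B,A]}$. For then $X=S_{[B,A]}\rtimes X_1$ by Lemma \ref{lem-bad}(a), and induction applies to $X_1$.

If $X$ has a pair $(A,A)$, take $B=A$. Otherwise write $X=\tau\tr Z$ with $Z\preceq A-1$, where $\tau$ contains $(A,b)$ exactly $k_b$ times.

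\smallskip
\noindent\emph{Step 1: every $k_b$ is even, and $Z$ is unitary.} All composition factors of $\prod_bS_b^{\lceil k_b/2\rceil}\rtimes X$ are unitary. Comparing data and using Lemma \ref{lem-bad}, we see that one of them is
\[\prod_bS_{[b,A]}^{\lfloor k_b/2\rfloor}\rtimes Y,\qquad Y=\prod_{k_b\text{ odd}}\tau_b\rtimes Z .\]
So $Y$ is irreducible and unitary.

Suppose some $k_b$ is odd. Write $Y=\tau_b\rtimes Y'$ and $\tau_b=\langle J+\frac12,J-\frac12\rangle$, where $J\subset\Z$. The modules
\[Y_s=\langle J+s,J-s\rangle\rtimes Y'\]
are irreducible for $\frac12\le s<1$, by Lemmas \ref{lem-std}(b) and \ref{lem-dps}(a). They are Hermitian, so by continuity they are all unitary, and so is every composition factor of $Y_1$. By Lemmas \ref{lem-std}(b) and \ref{lem-dps}(c), one of those factors has a non-unitary integral part. This contradicts Theorem \ref{thm-main}. Hence every $k_b$ is even, and $Z=Y$ is unitary.

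\smallskip
\noindent\emph{Step 2.} By induction, $Z=S_{J_1}\times\dots\times S_{J_l}\rtimes\one$. Choose $B$ with $k_B\ge2$. If $B=A-1$, we are done. Otherwise put $I=[B,A-1]$ and $J=[B+1,A-1]$. It suffices to show that $J$ is one of the $J_i$.

Let $W$ be the composition factor of $S_J\rtimes X$ obtained by adjoining the pairs of $S_J$. Write $\tau=(A,B)\times(A,B)\times\tau'$. Then $W=S_{[B,A]}\rtimes(\tau'\tr Z)$, so \eqref{eq-add} gives
\[g_I(W)\ge2+g_I(Z).\]

Since $S_J\rtimes X$ is unitary, $W$ is a submodule of it, and hence of $S_J\times\tau^h\rtimes Z$. Order the factors of $\tau^h$ so that the copies of $(B,A)$ come last, and let $w$ be a word for $Z$. By Lemma \ref{lem-sub}, $g_I(W)$ is at most $\gamma_I$ of a word
\[J\,A\cdots A\,w\,B\cdots B\,w'\,J ,\]
where $w'$ has no letter $B$. In any subsequence $A-1,\dots,B$, the letters before $B$ lie in the initial $J$ or in $w$. In a disjoint family, at most one subsequence meets the initial $J$, since it must then begin there. Thus
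\[g_I(W)\le1+g_J(Z).\]
Therefore $g_J(Z)>g_I(Z)$. By \eqref{eq-add}, some $J_i$ contains $J$ but not $B$. As $Z\preceq A-1$, this $J_i$ equals $J$.
\end{proof}

\section{Arthur packets and Dirac series}\label{sec-app}
By M\oe glin and Renard \cite{MR}, the members of the Arthur packets of $U(p,q)$ of good parity are the nonzero weakly fair $\Aq$-modules. The packets with all letters in $\frac12+\Z$ are the single modules of Theorem \ref{thm-bad}. So Theorems \ref{thm-main} and \ref{thm-bad} answer the question of \cite{AM} for $U(p,q)$.

\begin{corollary}
An irreducible module of $U(p,q)$ whose infinitesimal character is integral on the coroots is unitary if and only if it is of Arthur type. The integral part of any irreducible unitary module with real infinitesimal character is of Arthur type.
\end{corollary}

We also obtain \cite[Conjecture 1.3]{DW}.

\begin{corollary}
Every irreducible unitary module of $U(p,q)$ with nonzero Dirac cohomology is a weakly fair $\Aq$-module.
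\end{corollary}
\begin{proof}
By \cite{HP}, $\Lambda$ is conjugate to $\gamma+\rho_c$, where $\gamma$ is a weight of the tensor product of the module with the spin module. Such a $\gamma$ lies in $-\rho_n+\Z^n$, where $\rho_n=\rho-\rho_c$. Since $2\rho_n\in\Z^n$, we get $\Lambda\in\rho+\Z^n$, and Theorem \ref{thm-main} applies.
\end{proof}
The weakly fair $\Aq$-modules with nonzero Dirac cohomology are determined in \cite{DW}. So this completes the classification of the Dirac series of $U(p,q)$.

\end{document}
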